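# Quantized Kähler–Ricci solitons on singular Fano varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a log Fano pair with arbitrary klt singularities admit a Kähler–Ricci soliton, or more generally a $g$-soliton. We prove that it admits quantized solitons at every sufficiently large Cartier level, unique up to automorphisms. Their potentials converge to the soliton uniformly on the whole variety and smoothly on the regular locus of the pair. This extends theorems of Berman–Witt Nyström, Takahashi and Ioos from manifolds to singular varieties, and settles an existence problem raised by Berman and Witt Nyström.

## 1. Introduction

### Setting

Let $(X,D)$ be a log Fano pair of dimension $n$. Thus $X$ is normal and projective, $D$ is an effective $\mathbb Q$-divisor, $(X,D)$ is klt, and $L=-(K_X+D)$ is ample. Put $X^\circ=X_{\rm reg}\setminus\operatorname{Supp}D$.

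We write metrics on $L$ additively. A bounded metric $u$ defines a finite measure $e^{-u}$ on $X$. In holomorphic coordinates on $X^\circ$, $u$ is a function and this measure is $e^{-u}$ times Lebesgue measure. Put $\mu_u=e^{-u}/\int_Xe^{-u}$.

Fix a maximal compact torus $T\subset\operatorname{Aut}(X,D)$, possibly trivial. It acts canonically on $L$, with moment polytope $P\subset\mathfrak t^*$. Let $\mathcal P$ be the set of bounded $T$-invariant psh metrics on $L$. Let $g>0$ be a smooth function on $P$ with integral $1$ for the Duistermaat–Heckman probability measure $\mathrm{DH}$. A **$g$-soliton** is a metric $\phi\in\mathcal P$ such that
$$\mathrm{MA}_g(\phi):=g(m_\phi)\,\mathrm{MA}(\phi)=\mu_\phi .$$
Here $\mathrm{MA}(\phi)=(dd^c\phi)^n/L^n$, $m_\phi$ is the moment map, and the product is understood as in [BWN]. Constant $g$ gives Kähler–Einstein metrics, exponential $g$ gives Kähler–Ricci solitons, and affine $g$ gives Mabuchi solitons.

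Throughout, $k$ is a large integer such that $kL$ is Cartier. Write $H^0(X,kL)=\bigoplus_\alpha\mathcal R_{k,\alpha}$, where $\mathcal R_{k,\alpha}$ has weight $k\alpha$ and $\alpha\in P$. Let $N$ be the total dimension, and list the $\alpha$'s with multiplicity as $\alpha_1,\dots,\alpha_N$. Let $\mathcal H_k$ be the space of $T$-invariant Hermitian inner products on $H^0(X,kL)$. For $H\in\mathcal H_k$ with orthonormal basis $(s_i)$, put
$$FS(H)=\frac1k\log\Big(\frac1N\sum_i|s_i|^2\Big).$$
Given a positive function $g_k$ on $P$, we call $H$ a **quantized $g_k$-soliton** if
$$\int_X|s|^2e^{-kFS(H)}\,d\mu_{FS(H)}=g_k(\alpha)\|s\|_H^2\qquad\text{for all }\alpha\text{ and all }s\in\mathcal R_{k,\alpha}.\tag{1}$$
This is the definition used in [BWN, Ta]. As explained in §2, it forces
$$\sum_i g_k(\alpha_i)=N,\qquad\sum_i g_k(\alpha_i)\alpha_i=0.\tag{2}$$

Call $(g_k)$ **admissible** if (2) holds and $g_k\to g$ in $C^\infty(P)$. If a $g$-soliton exists, there is a canonical admissible sequence $g_k=c_k\,g\,e^{\langle\cdot,\xi_k\rangle}$ (see §3). For Kähler–Ricci solitons on manifolds, these are the weights attached to Takahashi's vector fields $V_k$.

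### Previous results

The following results concern smooth $X$ with $D=0$.

* Berman–Boucksom–Guedj–Zeriahi [BBGZ] proved existence and weak convergence of anticanonically balanced metrics on Kähler–Einstein manifolds with discrete automorphism group.
* Berman–Witt Nyström [BWN, Theorem 1.7] treated solitons, assuming coercivity and the vanishing of all higher order modified Futaki invariants.
* Takahashi [Ta, Theorem 1.2] removed the vanishing assumption by introducing the $V_k$. The convergence is again weak. By Darvas–Rubinstein [DR], his coercivity hypothesis follows from the existence of a soliton.
* The strongest result I know is due to Ioos [Io, Theorem 1.1]. He proves smooth convergence at rate $O(1/k)$ on every Fano manifold with a Kähler–Ricci soliton, and remarks that his proof extends to $g$-solitons.

Algebraic criteria at a fixed level are given in [RTZ, Ha].

These convergence proofs use uniform Bergman kernel asymptotics, which fail at singular points. After their Theorem 1.7, Berman and Witt Nyström write that the extension to singular Fano varieties "seems challenging" even for discrete automorphism group. They add that the existence statement "may then even turn out to be false", because its analogue for Chow stability is false.

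### The new result

**Theorem.** *Let $(X,D)$ be any log Fano pair and $(g_k)$ an admissible sequence. Suppose that $\phi$ is a $g$-soliton.*

1. *For all sufficiently large $k$ there is a quantized $g_k$-soliton $H_k\in\mathcal H_k$. It is unique up to scaling and the action of $T_{\mathbb C}$.*
2. *The $H_k$ can be chosen so that $\phi_k:=FS(H_k)\to\phi$ uniformly on $X$.*
3. *For any such choice, $\phi_k\to\phi$ in $C^\infty_{\rm loc}(X^\circ)$.*

*Conversely, if there are quantized $g_k$-solitons with uniformly bounded $FS(H_k)$ for infinitely many $k$, then a $g$-soliton exists.*

Taking $T$ trivial answers the question of Berman and Witt Nyström in the case they singled out.

**Corollary.** *A Kähler–Einstein log Fano pair with finite automorphism group has an anticanonically balanced metric, unique up to scale, for every large $k$. The normalized potentials converge to the Kähler–Einstein potential in $C^0(X)\cap C^\infty_{\rm loc}(X^\circ)$.*

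The new content is the case where $X$ is singular or $D\ne0$. No information on the soliton near $X\setminus X^\circ$ is used beyond continuity of its potential. We do not claim a rate of convergence.

Two estimates replace the global Bergman kernel expansion. The first (§4) is a quantized version of Kołodziej's $L^\infty$ estimate [Ko], proved by De Giorgi iteration on the eigenvalues of $H$. The second (§§5–7) is an interior regularity theorem for (1), modelled on Savin's small perturbation theorem [Sa].

## 2. Preliminaries

Constants are always independent of $k$. For $\xi\in\mathfrak t$, let $\sigma_\xi\in T_{\mathbb C}$ be the element whose pull-back acts on $\mathcal R_{k,\alpha}$ by $e^{k\langle\alpha,\xi\rangle/2}$. Then $\langle m_u,\xi\rangle=\frac d{dt}\big|_{0}\sigma_{t\xi}^*u$. The group $G=\mathfrak t\times\mathbb R$ acts on $\mathcal P$ by $u\mapsto\sigma_\xi^*u+c$.

Call a metric **algebraic** if it equals $\frac1l\log\sum|f_j|^2$, where the $f_j\in H^0(X,lL)$ are weight vectors defining a projective embedding. We use four known facts.

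**(A) Variational theory** ([BWN, §§2–3]; [HL, §§2–3] for pairs and general $g$). There is a functional $\mathcal E$ on $\mathcal P$, continuous along decreasing sequences, with
$$\mathcal E(u)-\mathcal E(v)=\int_0^1\!\!\int_X(u-v)\,\mathrm{MA}_g(v+t(u-v))\,dt.$$
Put $\mathcal L(u)=-\log\int_Xe^{-u}$. The $g$-solitons are exactly the minimizers of $\mathcal D=\mathcal L-\mathcal E$. If one exists, the connected centralizer of $T$ in $\operatorname{Aut}(X,D)$ is reductive and acts transitively on the solitons modulo constants. Since $T$ is maximal, this group is $T_{\mathbb C}$, so the solitons form one $G$-orbit.

**(B) Regularity** ([BWN, Theorems 1.2 and 1.3], [HL]). A $g$-soliton is continuous on $X$, and smooth and strictly psh on $X^\circ$.

**(C) Convexity** ([Bn], [BBEGZ, Appendix C]). If the $u_t$ are bounded and $(t,x)\mapsto u_{\operatorname{Re}t}(x)$ is psh, then $t\mapsto\mathcal L(u_t)$ is convex.

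**(D) Approximation.** Every $u\in\mathcal P$ is a decreasing limit of algebraic metrics. By Dini's theorem the limit is uniform if $u$ is continuous.

To see (D), embed $X$ equivariantly in a projective space. By [CGZ], $u$ is a decreasing limit of restrictions of smooth positively curved metrics on that space. Average these over $T$, approximate them uniformly by Bergman metrics [Ti], and add small constants to restore monotonicity.

Compactness of psh metrics and Hartogs' lemma are applied on a fixed log resolution $Y\to X$.

### The quantized Ding functional

Let $(e_i)$ be an $H'$-orthonormal basis of weight vectors and let $\lambda\in\mathbb R^N$. Denote by $H'(\lambda)$ the inner product for which $(e^{k\lambda_i/2}e_i)$ is orthonormal. Every $H\in\mathcal H_k$ has this form for a suitable basis. We call the $\lambda_i$ the **exponents** of $H$ relative to $H'$. The formula $d(H,H')=\max|\lambda_i|$ defines a distance with compact closed balls.

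Define $\mathcal E_k$, up to a constant, by
$$\mathcal E_k(H)-\mathcal E_k(H')=-\frac1{kN}\sum_\alpha g_k(\alpha)\log\det(H/H')|_{\mathcal R_{k,\alpha}}=\frac1N\sum_i g_k(\alpha_i)\lambda_i,$$
and put $\mathcal D_k=\mathcal L\circ FS-\mathcal E_k$. Differentiating in $\lambda_i$ shows that (1) is the critical point equation of $\mathcal D_k$. By (C), $t\mapsto\mathcal D_k(H'(t\lambda))$ is convex, so critical points are global minimizers.

The group $G$ acts on $\mathcal H_k$ by adding $\langle\alpha_i,\xi\rangle+c$ to $\lambda_i$, and $FS$ is equivariant. This action changes $\mathcal D_k$ by a linear function of $(\xi,c)$, which vanishes exactly when (2) holds. So (2) is necessary for (1), and it makes $\mathcal D_k$ invariant under $G$.

## 3. Convergence of the functionals

This section adapts arguments of [Be, BBGZ, BWN]. Fix an algebraic metric $\psi_0$ and put $\nu=\mathrm{MA}(\psi_0)$. The curvature forms of any two algebraic metrics are uniformly comparable, because both are Kähler forms on the compact complex space $X$. Define $H_k^\psi\in\mathcal H_k$ by
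$$\|s\|^2=\int_X|s|^2e^{-k\psi}d\nu .$$
Normalize $\mathcal E(\psi_0)=0=\mathcal E_k(H_k^{\psi_0})$. Recall that $N\sim L^nk^n/n!$.

**Lemma 1.** *Let $\psi$ be a convex combination of two algebraic metrics, let $(e_i)$ be an $H_k^\psi$-orthonormal weight basis, and put $\beta_k=\frac1N\sum|e_i|^2e^{-k\psi}$.*

*(a) We have $\beta_k\le C$. If $\psi$ is algebraic then also $\beta_k\ge C^{-1}$, so $FS(H^\psi_k)=\psi+O(1/k)$.*

*(b) For $f\in C^0(P)$, the measures $\frac1N\sum f(\alpha_i)|e_i|^2e^{-k\psi}\nu$ converge to $f(m_\psi)\mathrm{MA}(\psi)$ in total variation.*

*Proof.* (a) We use $N\beta_k(x)=\sup_{\|s\|=1}|s|^2e^{-k\psi}(x)$. In a local embedding of $X$, write $\psi=\ell+O(|\cdot-x|^2)$ with $\ell$ real affine. Apply Lelong's sub-mean value inequality on the analytic set $X\cap B(x,k^{-1/2})$ to the psh function $|s|^2e^{-k\ell}$. This gives $N\beta_k\le Ck^n$.

Now let $\psi=\frac1l\log\sum|f_j|^2$. Write $k=al+b$, with $b$ in a fixed finite set of integers for which $bL$ is Cartier and globally generated. Given $x$, a linear combination $f_x$ of the $f_j$ satisfies $|f_x|^2e^{-l\psi}=\cos^2d_{FS}(x,\cdot)$. Choose $s'\in H^0(X,bL)$ with $|s'|^2e^{-b\psi}\le C$ everywhere and equal to $1$ at $x$. Extrinsic balls of radius $t$ have $\nu$-measure at most $Ct^{2n}$, by Lelong's monotonicity formula. Hence $\|f_x^as'\|^2\le Ck^{-n}$, which gives the lower bound.

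(b) At a regular point, use the second order Taylor expansion of $\psi$ and the sub-mean value inequality on balls of radius $Mk^{-1/2}$. Letting $M\to\infty$ gives the usual local bound $\limsup\beta_k\le \mathrm{MA}(\psi)/\nu$. Both $\beta_k$ and $\mathrm{MA}(\psi)/\nu$ have integral $1$, and $\beta_k\le C$. So $\beta_k\to\mathrm{MA}(\psi)/\nu$ in $L^1(\nu)$.

The formula for an algebraic metric gives $\sigma_\xi^*\psi\le\psi+\langle m_\psi,\xi\rangle+C|\xi|^2$ for all $\xi$. Evaluate the bound $|e_i|^2e^{-k\psi}\le CN$ at $\sigma_\xi x$ and optimize in $\xi$. This gives
$$|e_i|^2e^{-k\psi}(x)\le CNe^{-ck|\alpha_i-m_\psi(x)|^2}.$$
The terms with $|\alpha_i-m_\psi(x)|>k^{-1/3}$ are therefore negligible, and (b) follows. ∎

In particular $\frac1N\sum\delta_{\alpha_i}\to\mathrm{DH}$. If a $g$-soliton exists, then $\int_P\alpha\, g\,d\mathrm{DH}=0$, because
$$\mathcal D(\sigma_\xi^*\psi_0)=\mathcal D(\psi_0)-\int_P\langle\alpha,\xi\rangle g\,d\mathrm{DH}$$
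is bounded below. The strictly convex functions $\frac1N\sum g(\alpha_i)e^{\langle\alpha_i,\xi\rangle}$ then converge locally uniformly to a strictly convex function minimized at $0$. So they have minimizers $\xi_k\to0$. With a normalizing constant $c_k\to1$, the sequence $c_kge^{\langle\cdot,\xi_k\rangle}$ is admissible.

**Lemma 2.** *Let $\psi$ be algebraic.*

*(a) $\mathcal E_k(H_k^\psi)\to\mathcal E(\psi)$ and $\mathcal D_k(H_k^\psi)\to\mathcal D(\psi)$.*

*(b) If $FS(H)\le\psi+t$, the exponents of $H$ relative to $H_k^\psi$ are at most $t+k^{-1}\log N$.*

*(c) If $FS(H_k)$ is uniformly bounded, then along a subsequence it converges in $L^1$ and almost everywhere to some $u\in\mathcal P$ with $\mathcal D(u)\le\liminf\mathcal D_k(H_k)$.*

*Proof.* (a) Put $\psi_t=\psi_0+t(\psi-\psi_0)$, with orthonormal weight bases $(e_{i,t})$. Then
$$\frac d{dt}\mathcal E_k(H_k^{\psi_t})=\int_X(\psi-\psi_0)\frac1N\sum_i g_k(\alpha_i)|e_{i,t}|^2e^{-k\psi_t}d\nu .$$
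Apply Lemma 1 and dominated convergence in $t$.

(b) Integrate the inequality $e^{k\lambda_i}|e_i|^2e^{-k\psi}\le Ne^{kt}$ against $\nu$.

(c) A convergent subsequence exists by compactness, and $\mathcal L$ converges along it by dominated convergence. Let $\psi\ge u$ be algebraic. Hartogs' lemma gives $FS(H_k)\le\psi+o(1)$, so (a) and (b) give $\limsup\mathcal E_k(H_k)\le\mathcal E(\psi)$. Let $\psi$ decrease to $u$. ∎

**Proof of the converse in the Theorem.** Each $H_k$ minimizes $\mathcal D_k$. By Lemma 2, a limit $u$ of the $FS(H_k)$ satisfies $\mathcal D(u)\le\mathcal D(\psi)$ for every algebraic $\psi$. By (D) and (A), $u$ is a soliton. ∎

## 4. The uniform estimate

Fix an algebraic metric $\psi$. Constants in this section may depend on $\psi$. The first lemma says that deleting a small proportion of an orthonormal basis creates only mild singularities.

**Lemma 3.** *There are $\eta,\varepsilon_0,c,C>0$ with the following property. Let $(e_i)$ be $H_k^\psi$-orthonormal, and let $I$ be a set of $\varepsilon N$ indices, where $0<\varepsilon\le\varepsilon_0$. Put*
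$$w=\frac1k\log\Big(\frac1N\sum_{i\notin I}|e_i|^2e^{-k\psi}\Big),\qquad a=c\,\varepsilon^{-\eta}.$$
*Then $a\le k$ and $\int_Xe^{-aw}d\mu_\psi\le C$.*

*Proof.* By Lemma 1(a), $w\le C/k$ everywhere. The deleted terms $\frac1N\sum_{i\in I}|e_i|^2e^{-k\psi}$ have integral $\varepsilon$, and $\beta_k\ge C^{-1}$. So $w\ge-C/k$ outside a set $S$ with $\nu(S)\le C\varepsilon$.

Fix a Kähler form $\omega_Y\ge dd^c\psi$ on $Y$, with volume form $dV$. The density $\nu/dV$ is locally comparable to a nonzero sum of squared moduli of holomorphic functions, so a small negative power of it is integrable. Hölder's inequality gives $dV(S)\le C\varepsilon^{n\eta}$ for some $0<\eta\le1/n$.

Put $t=C_1\varepsilon^{\eta/2}$, with $C_1$ large and then $\varepsilon_0$ small. Every ball of radius $t$ in $Y$ contains a point outside $S$. Since $\varepsilon\ge1/N$, we have $\varepsilon^{-\eta}\le Ck$. Thus $1/k\le Ct^2$, and $a\le k$ if $c$ is small.

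We can therefore cover $Y$ by $O(t^{-2n})$ coordinate balls of radius comparable to $t$, at whose centres $w\ge-Ct^2$. Rescale the double of each ball to the unit ball. There the function $t^{-2}w+C|z|^2$ is psh, at most $C$, and at least $-C$ at the origin. By the uniform integrability theorem [Hö, Theorem 4.4.5], the mean of $e^{-c'w/t^2}$ on each ball is at most $C$. Summing gives $\int_Ye^{-c'w/t^2}dV\le C$.

By the klt condition, $\mu_\psi/dV\in L^p$ for some $p>1$. Hölder's inequality finishes the proof. ∎

For $H=H_k^\psi(\lambda)$ and $t\ge0$, let $H^t$ be the **truncation** of $H$, with exponents $\max(\lambda_i,-t)$ in the same basis. Put
$$\varepsilon(t)=\frac{\#\{i:\lambda_i<-t\}}N,\qquad\Phi(t)=\int_t^\infty\varepsilon=\frac1N\sum_i(-t-\lambda_i)_+ .$$
Since the $g_k$ are uniformly positive,
$$\mathcal E_k(H^t)-\mathcal E_k(H)\ge c\,\Phi(t).\tag{3}$$
In contrast, the change in $\mathcal L$ is quadratic in $\Phi$.

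**Lemma 4.** *Let $q=1+2/\eta$. If $d(H,H_k^\psi)\le M$, then for $t\ge0$ and $0<s\le1$,*
$$\mathcal L(FS(H^{t+s}))-\mathcal L(FS(H))\le C_M\,s^{-q}\,\Phi(t)^2 .$$

*Proof.* For all but finitely many $t$,
$$J(t):=-\frac d{dt}\mathcal L(FS(H^t))=\int_X\frac{\sum_{\lambda_i<-t}e^{-kt}|e_i|^2}{\sum_ie^{k\max(\lambda_i,-t)}|e_i|^2}\,d\mu_{FS(H^t)} .$$
Also $\mu_{FS(H^t)}\le C_M\mu_\psi$. We claim that, for $t\ge s$,
$$J(t)\le Cs^{-2/\eta}\varepsilon(t-s)^2 .$$
This is clear if $\varepsilon(t-s)=0$, when $J(t)=0$. It is also clear if $\varepsilon(t-s)>\varepsilon_0$, since $J\le1$. Otherwise apply Lemma 3 to $I=\{i:\lambda_i<-(t-s)\}$. As $a\le k$, the integrand is at most
$$\min(1,Ce^{-k(s+w)})\le Ce^{-a(s+w)}.$$
Hence $J(t)\le Ce^{-as}\le C(as)^{-2/\eta}$, which is the claim.

Since $s\,\varepsilon(t+s)\le\Phi(t)$, the claim gives
$$\int_{t+2s}^\infty J\le Cs^{-2/\eta}\varepsilon(t+s)\Phi(t+s)\le Cs^{-q}\Phi(t)^2 .$$
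Finally, $H^t=H$ for $t\ge M$. Replace $s$ by $s/2$. ∎

Now let $\phi$ be a soliton and $0<\theta\le1/10$. By (B) and (D), choose $\psi$ algebraic with $|\psi-\phi|\le\theta$. Put $\mathcal B_k=\{H:d(H,H_k^\psi)\le1\}$.

**Proposition 5.** *Suppose that, along a sequence $k\to\infty$, the distances $d(H_k,H_k^\psi)$ are bounded and $\mathcal D_k(H_k)\le\min_{\mathcal B_k}\mathcal D_k$. Then there is $\sigma\in G$ such that $d(\sigma H_k,H_k^\psi)\le2\theta$ along a subsequence.*

*Proof.* If $\psi'$ is algebraic and uniformly close to $\phi$, then $H_k^{\psi'}\in\mathcal B_k$. Lemma 2(a) thus gives $\limsup\mathcal D_k(H_k)\le\mathcal D(\phi)$. By Lemma 2(c) and (A), a subsequence of $FS(H_k)$ converges to a soliton. After applying a fixed $\sigma\in G$, which preserves the hypotheses, we may assume that $FS(H_k)\to\phi$ in $L^1$ and almost everywhere.

Hartogs' lemma gives $FS(H_k)\le\psi+\theta+o(1)$. By Lemma 2(b), all exponents of $H_k$ are at most $2\theta$ for large $k$. So $H_k^t\in\mathcal B_k$ for $\theta\le t\le2\theta$, and hence $\mathcal D_k(H_k)\le\mathcal D_k(H_k^t)$. By (3),
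$$c\,\Phi(t)\le\mathcal L(FS(H_k^t))-\mathcal L(FS(H_k))\qquad(\theta\le t\le2\theta).\tag{4}$$

We have
$$FS(H_k)\le FS(H_k^\theta)\le\max(FS(H_k),\psi-\theta)+O(1/k).$$
Both outer terms converge boundedly almost everywhere to $\phi$. So (4) gives $\Phi(\theta)\to0$ as $k\to\infty$.

Put $t_j=2\theta-2^{-j}\theta$. Lemma 4 and (4) give
$$\Phi(t_{j+1})\le C\theta^{-q}2^{q(j+1)}\Phi(t_j)^2 .$$
Once $C\theta^{-q}4^q\Phi(\theta)\le1$, induction yields $\Phi(t_j)\le2^{-qj}\Phi(\theta)$. Hence $\Phi(2\theta)=0$, so all exponents are at least $-2\theta$. ∎

**Proof of parts 1 and 2.** The functional $\mathcal D_k$ has a minimizer on the compact set $\mathcal B_k$. Proposition 5 applies to every subsequence of these minimizers, and $\mathcal D_k$ is $G$-invariant. So for all large $k$, some minimizer $H_k$ satisfies $d(H_k,H_k^\psi)\le2\theta$. It is interior to $\mathcal B_k$, hence critical, hence a quantized soliton. Moreover $|FS(H_k)-\phi|\le3\theta+O(1/k)$. As $\theta$ is arbitrary, a diagonal argument proves part 2.

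For uniqueness, take $\theta=1/10$. Suppose that for infinitely many $k$ there is a critical point $H_k(\lambda)\notin G\cdot H_k$. The function $t\mapsto\mathcal D_k(H_k(t\lambda))$ is convex and critical at $0$ and $1$, so it is constant on $[0,1]$. It is real analytic, so it is constant on $\mathbb R$.

Let $\mathcal A\subset\mathbb R^N$ be the subspace of vectors $(\langle\alpha_i,\xi\rangle+c)_i$. Since $\lambda\notin\mathcal A$, there is $\lambda'\in\mathbb R\lambda+\mathcal A$ with $\|\lambda'\|_\infty=\operatorname{dist}_\infty(\lambda',\mathcal A)=1$. Then $H_k'=H_k(\lambda')$ minimizes $\mathcal D_k$ and satisfies $d(H'_k,H_k^\psi)\le2$. Also $d(\sigma H_k',H_k)\ge1$ for all $\sigma\in G$. But Proposition 5 gives $d(\sigma H'_k,H_k)\le4\theta<1$ along a subsequence, a contradiction. ∎

## 5. The local form of the equation

It remains to prove part 3. After adding a convergent sequence of constants, assume $\int e^{-\phi_k}=1$. Put $h=(k+1)^{-1/2}$ and fix a coordinate chart $U\Subset X^\circ$. All estimates are uniform for base points in a compact subset of $U$. A family of polynomials is **bounded** if its degrees and coefficients are bounded.

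Let $K_k$ be the Bergman kernel, on the diagonal, of the norm $\int_X|s|^2e^{-\phi_k/h^2}$ on $H^0(X,kL)$. On $U$ put
$$F_k=\log\big((\pi h^2)^nK_k\big)-\phi_k/h^2 .$$
Let $(s_i)$ be an $H_k$-orthonormal weight basis. For a function $f$ on $P$, write
$$\mathbb E_xf(\alpha)=\frac{\sum f(\alpha_i)|s_i(x)|^2}{\sum|s_i(x)|^2}.$$
By (1), $K_k=\sum|s_i|^2/g_k(\alpha_i)$. Thus
$$F_k(x)=\log(N\pi^nh^{2n})-\phi_k(x)+\log\mathbb E_x\big[1/g_k(\alpha)\big].\tag{5}$$
In particular $F_k$ is uniformly bounded. We also have
$$\log\mathbb E_xe^{k\langle\alpha,\xi\rangle}=k(\sigma_\xi^*\phi_k-\phi_k)(x),\tag{6}$$
where, for small $\xi$, $\sigma_\xi^*\phi_k=\phi_k\circ\sigma_\xi-\log|\det d\sigma_\xi|^2$ in the chart.

**Lemma 6.** *Fix $\rho>0$ and let $h\le r\le1$. Suppose that $|\phi_k-\ell|\le C(r+|\cdot-x_0|)^2$ on $B(x_0,\rho)$, where $\ell$ is affine with bounded coefficients. Then there is $\alpha_*\in P$ such that, for all $j\ge1$,*
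$$\mathbb E_x|\alpha-\alpha_*|^j\le C_j(r+|x-x_0|)^j .$$
*Consequently $|F_k(x)-F_k(x_0)|\le C(r+|x-x_0|)$.*

*Proof.* We may assume that $R=r+|x-x_0|$ is small. For $|\xi|\le R$, the hypothesis gives
$$(\sigma_\xi^*\phi_k-\phi_k)(x)=\langle\alpha_*,\xi\rangle+O(R^2),$$
where $\alpha_*\in\mathfrak t^*$ depends only on $\ell$ and $x_0$. By (6), $\mathbb E_xe^{k\langle\alpha-\alpha_*,\xi\rangle}\le e^{CkR^2}$. Since $2kR^2\ge1$, Jensen's inequality gives $\mathbb E_xe^{\langle\alpha-\alpha_*,e\rangle/(2R)}\le C$ for every unit vector $e$. This bounds all moments. Replacing $\alpha_*$ by its nearest point in $P$ only improves the bounds. The last assertion follows from (5). ∎

For fixed small $\rho>0$, put $\Omega=\{\zeta\in\mathbb C^n:|\zeta|<\rho/h\}$ and $\|f\|_\Psi^2=\pi^{-n}\int_\Omega|f|^2e^{-\Psi}$.

**Lemma 7.** *Let $\ell$ be a pluriharmonic polynomial with $\ell(x)=\phi_k(x)$, and put $\Psi(\zeta)=h^{-2}(\phi_k-\ell)(x+h\zeta)$.*

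*(a) $e^{-F_k(x)}\ge\inf\{\|f\|_\Psi^2:f\in\mathcal O(\Omega),\ f(0)=1\}$.*

*(b) Suppose that $\Psi\ge c|\zeta|^2$ for $\rho/2\le h|\zeta|<\rho$, with $c>0$ fixed. Then $e^{-F_k(x)}\le\|f\|^2_\Psi+O(h^\infty)$ for $f$ in any bounded family of holomorphic polynomials with $f(0)=1$.*

*Proof.* Write $\ell=2\operatorname{Re}q$ with $q$ holomorphic. Associate to $f$ the local section $s_f=f((\cdot-x)/h)e^{q/h^2}$. Part (a) follows by restricting global sections to $B(x,\rho)$.

For (b), take a cutoff $\chi$ supported in $B(x,\rho)$ and equal to $1$ on $B(x,\rho/2)$. The form $s_f\bar\partial\chi$ has norm $O(e^{-c'/h^2})$ for the weight $\phi_k/h^2$. Since $\phi_k\to\phi$ uniformly on all of $X$, changing between the weights $\phi_k/h^2$ and $\phi/h^2$ costs only a factor $e^{o(1)/h^2}$.

On $X^\circ$ we have $kL=K_{X^\circ}+(k+1)L$, and $X^\circ$ carries a complete Kähler metric. The Hörmander–Demailly estimate [De], with the positively curved weight $(k+1)\phi$, solves $\bar\partial v=s_f\bar\partial\chi$. The solution has norm $O(e^{-c''/h^2})$ for both weights. The sub-mean value inequality on $B(x,h)$, where $\phi_k$ has oscillation $o(1)$, shows that $|v(x)|^2e^{-\phi_k(x)/h^2}$ is also exponentially small.

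The section $\chi s_f-v$ is holomorphic on $X^\circ$. Since $D$ is effective, it is locally $L^2$ on $X_{\rm reg}$, so it extends to $X_{\rm reg}$. It extends to $X$ by normality. Use it as a competitor for $K_k(x)$, and recall that $F_k$ is bounded. ∎

For a positive Hermitian form $A$, put
$$d\gamma_A=\pi^{-n}\det A\;e^{-A(\zeta)}d\zeta,\qquad\Delta_A=\sum A^{i\bar j}\partial_i\partial_{\bar j},\qquad\Gamma_\tau v(z)=\int v(z+\sqrt\tau\,\zeta)\,d\gamma_A(\zeta).$$
Thus $\Gamma_\tau=e^{\tau\Delta_A}$.

We say that a sequence $(u_k)$ of functions on $U$ is **of class $\mathcal C^s$** if the following holds. For each compact $S\subset U$ there are $\rho,C>0$ and a bounded family of polynomials $Q_{k,x_0}$ such that, for large $k$,
$$|u_k(x)-Q_{k,x_0}(x)|\le C(h+|x-x_0|)^s\qquad(x_0\in S,\ |x-x_0|<\rho).$$
This class is closed under sums, products and composition with smooth functions. We shall show that $(\phi_k)$ is of class $\mathcal C^s$ for every $s$.

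## 6. The second order estimate

**Proposition 8.** *The sequence $(\phi_k)$ is of class $\mathcal C^{5/2}$.*

The proof is a blow-up argument above the microscopic scale $h$, in the spirit of [AL, Sa, Se]. Step 4 uses sliding paraboloids on a grid, as in the nonlocal Alexandrov–Bakelman–Pucci estimate of [CS].

*Proof.* **Step 1: blow-up.** Fix a compact set $S\subset U$. Let
$$e_k(x,r)=\min_{\deg Q\le2}\ \sup_{B(x,r)}|\phi_k-Q| .$$
Since $\phi$ is smooth, for small $\rho$ we have
$$e_k(x,r)\le\tfrac12r^{5/2}+\|\phi_k-\phi\|_\infty\qquad(x\in S,\ r\le2\rho).\tag{7}$$

Suppose that $e_k(x,r')\le r'^{5/2}$ for all $r'\in[r,2\rho]$, and let $Q$ be optimal at radius $r$. Comparing the optimal polynomials at successive dyadic radii gives
$$|\phi_k-Q|\le C_0(r+|\cdot-x|)^{5/2}\quad\text{on }B(x,2\rho),\tag{8}$$
with $C_0$ depending only on $n$. The same comparison shows that, for large $k$, the 2-jets of $Q$ and $\phi$ at $x$ differ by $O(\rho^{1/2})$. We fix $\rho$ so small that the complex Hessian $A$ of any such $Q$ lies in a fixed compact set of positive forms and satisfies
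$$A(\zeta)\ge12\,C_0\,\rho^{1/2}|\zeta|^2 .$$

By (8), it suffices to find $R_0$ such that $e_k(x,r)\le r^{5/2}$ for all large $k$, all $x\in S$ and all $r\in[R_0h,2\rho]$. Suppose there is no such $R_0$. Then along a subsequence there are $x_k\in S$ for which the largest $r=r_k\le2\rho$ with $e_k(x_k,r)\ge r^{5/2}$ satisfies $r/h\to\infty$. By (7), $r\to0$, and by continuity $e_k(x_k,r)=r^{5/2}$.

Let $Q_k$ be optimal at this radius, with complex Hessian $A=A_k$. Put
$$\epsilon=r^{1/2}\to0,\qquad\delta=h/r\to0,\qquad v_k(z)=r^{-5/2}(\phi_k-Q_k)(x_k+rz),$$
and extend $v_k$ by zero for $|z|\ge2\rho/r$. Then
$$|v_k(z)|\le C_0(1+|z|)^{5/2},\qquad\min_{\deg Q\le2}\ \sup_{B(0,1)}|v_k-Q|=1.\tag{9}$$
We shall show that a subsequence of $v_k$ converges locally uniformly to a quadratic polynomial. This contradicts (9).

**Step 2: two inequalities.** Put $c_k=\epsilon^{-1}(F_k(x_k)-\log\det A)$. Let $z$ and $p$ range over bounded sets, and put $x=x_k+rz$. By (8) and Lemma 6,
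$$F_k(x)-\log\det A=\epsilon c_k+O(r)=\epsilon(c_k+o(1)).$$
For a suitable $\ell$, the weight in Lemma 7 is $\Psi=A+\epsilon W$, where
$$W(\zeta)=\delta^{-2}\big(v_k(z+\delta\zeta)-v_k(z)-\delta\,p\cdot\zeta\big).$$

The measure $\gamma_A|_\Omega$ is invariant under $\zeta\mapsto e^{i\vartheta}\zeta$. So $\int_\Omega\log|f|^2d\gamma_A\ge0$ for holomorphic $f$ with $f(0)=1$. Jensen's inequality and Lemma 7(a) give
$$F_k(x)-\log\det A\le\epsilon\int W\,d\gamma_A+O(h^\infty).$$
Since $\epsilon\ge h^{1/2}$, we obtain, locally uniformly,
$$\delta^{-2}(\Gamma_{\delta^2}v_k-v_k)\ge c_k-o(1).\tag{10}$$

For the opposite inequality, fix $t>0$. Where $\delta|\zeta|\ge t$, (9) gives
$$|W|\le C_t|\zeta|^2+3C_0\delta^{1/2}|\zeta|^{5/2}.$$
On this part of $\Omega$ we therefore have $\epsilon|W|\le A/2$ for large $k$, by the choice of $\rho$. So Lemma 7(b) applies with $f=1$. Using $e^{-y}\ge1-y$, it gives
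$$\int_\Omega\frac{1-e^{-\epsilon W}}\epsilon\,d\gamma_A\le c_k+o(1).$$
The region $\delta|\zeta|\ge t$ contributes $o(1)$, because there the integrand is bounded in absolute value by $|W|e^{A/2}$.

Now let $q$ belong to a bounded family of quadratic polynomials. Suppose that $q\le v_k$ on $B(z,t)$, with equality at $z$. Take $p=\nabla q(z)$. Then $W=q_2+\omega$, where $q_2$ is the homogeneous quadratic part of $q$ and
$$\omega(\zeta)=\delta^{-2}(v_k-q)(z+\delta\zeta)\ge0\qquad(\delta|\zeta|<t).$$
Write $1-e^{-\epsilon W}=(1-e^{-\epsilon q_2})+e^{-\epsilon q_2}(1-e^{-\epsilon\omega})$. Since $\int q_2\,d\gamma_A=\Delta_Aq$, we conclude that
$$\Delta_Aq+\frac12\int_{|\zeta|\le1}\frac{1-e^{-\epsilon\omega}}\epsilon\,d\gamma_A\le c_k+o(1).\tag{11}$$

Integrate (10) against a nonnegative test function and move $\Gamma_{\delta^2}-1$ onto the test function. This shows $c_k\le C$. Next apply (11) at a minimum point of $v_k+a|z|^2$ on $\overline B(0,2)$, which lies in $B(0,1)$ for a large fixed $a$. This shows $c_k\ge-C$.

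Pass to a subsequence such that $c_k\to c_\infty$, $A_k\to A_\infty$, and $v_k\to v$ weak-$*$ in $L^\infty_{\rm loc}$. By (10), $\Delta_{A_\infty}v\ge c_\infty$. So $v$ is subharmonic for $\Delta_{A_\infty}$ up to a quadratic polynomial. We take its upper semicontinuous representative, for which every point is a Lebesgue point.

**Step 3: if $z_k\to z_0$, then $\limsup v_k(z_k)\le v(z_0)$.** Put
$$\bar v_k=\delta^{-2}\int_0^{\delta^2}\Gamma_\tau v_k\,d\tau .$$
Then $\bar v_k\to v$ weakly, and $\Delta_A\bar v_k\ge-C$ locally by (10). By Hartogs' lemma the assertion holds for $\bar v_k$. It therefore holds for $\Gamma_{j\delta^2}\bar v_k$, for each fixed integer $j\ge1$.

Iterating (10), with (9) controlling the tails, gives $v_k\le\Gamma_{j\delta^2}v_k+o(1)$ locally uniformly. Also $|\partial_\tau\Gamma_\tau v_k|\le C/\tau$ locally for $\tau\le1$, so $|\Gamma_{j\delta^2}(v_k-\bar v_k)|\le C/j$ for large $k$. Let $k\to\infty$ and then $j\to\infty$.

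In particular $(v_k-v)_+\to0$ pointwise. Together with weak convergence, this gives $v_k\to v$ in $L^1_{\rm loc}$.

**Step 4: if $z_k\to z_0$, then $\liminf v_k(z_k)\ge v(z_0)$.** Put
$$b=\lim_{t\to0}\ \liminf_k\ \inf_{B(z_0,t)}v_k .$$
We must show $v(z_0)\le b$. In this step we work along a subsequence on which $v_k(z'_k)\to b$ for some $z'_k\to z_0$.

Let $\theta>0$. For every small $t$, we have $a:=\theta/t^2\ge1$, and $v_k\ge b-\theta$ on $\overline B(z_0,4t)$ for large $k$. For $y\in B(z_0,t)$, let $z(y)$ minimize $v_k+a|\cdot-y|^2$ on $\overline B(z_0,4t)$, with minimum value $b_y$. Testing at $z'_k$ gives $b_y\le b+2\theta$. Hence $|z(y)-y|<2t$. So the polynomial
$$q_y=b_y-a|\cdot-y|^2$$
lies below $v_k$ on $B(z(y),t)$ and touches it at $z(y)$.

For $q=q_y$, the integral in (11) is at most $Ca$ for large $k$, with $C$ independent of $\theta$, $t$ and $y$. For fixed $M$ and large $k$, its integrand is at least $Ma/2$ where $\omega>Ma$. So the set $\{|\zeta|\le1:\omega>Ma\}$ has measure at most $C/M$.

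Tile $\mathbb C^n$ by cubes of diameter $\delta$. We can then fix $M$, independent of $\theta$ and $t$, such that
$$0\le v_k-q_y\le Ma\delta^2\tag{12}$$
on at least three quarters of the cube containing $z(y)$.

If $z(y)$ and $z(y')$ lie in the same cube, then $|q_y-q_{y'}|\le Ma\delta^2$ on half of that cube. This difference is affine with gradient $2a(y-y')$, so $|y-y'|\le CM\delta$. As $y$ ranges over $B(z_0,t)$, the points $z(y)$ must therefore meet at least $c(t/\delta)^{2n}$ cubes. By (12), for large $k$,
$$\big|\{v_k\le b+3\theta\}\cap B(z_0,4t)\big|\ge c\,t^{2n},$$
with $c>0$ independent of $t$. By $L^1$ convergence the same bound holds for $v$. Since $z_0$ is a Lebesgue point, letting $t\to0$ gives $v(z_0)\le b+3\theta$. Now let $\theta\to0$.

**Step 5: conclusion.** By Steps 3 and 4, $v$ is continuous and $v_k\to v$ locally uniformly. Suppose a quadratic polynomial $q$ touches $v$ strictly from below. Then vertical translates of $q$ touch $v_k$ from below at nearby points, and (11) gives $\Delta_{A_\infty}q\le c_\infty$. So $v$ is a viscosity supersolution, as well as a subsolution, of $\Delta_{A_\infty}v=c_\infty$. It is therefore a classical solution on $\mathbb C^n$.

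By (9), $v$ grows at most like $|z|^{5/2}$. Liouville's theorem shows that it is a polynomial of degree at most two. This is the required contradiction. ∎

## 7. Higher order estimates

**Proposition 9.** *If $(\phi_k)$ is of class $\mathcal C^s$ with $s\ge5/2$, then it is of class $\mathcal C^{s+1/4}$.*

*Proof.* Put $s_1=s-\frac1{10}$, and choose a non-integer $s_2\in(s+\frac14,s+\frac3{10})$. Then
$$s_2-2\le\min(s_1-1,\ 2s_1-4).\tag{13}$$
Fix $x_0$, and write $Q=Q_{k,x_0}$, $u=\phi_k-Q$ and $R=h+|x-x_0|$. Since $\phi_k\to\phi$ and $s>2$, the 2-jets of $Q$ and $\phi$ at $x_0$ differ by $o(1)$. So the complex Hessian $A_x$ of $Q$ at $x$ is uniformly positive for $x$ near $x_0$. Put $A=A_{x_0}$.

**Step 1: derivatives.** We claim that, near $x_0$ and for every $j\ge0$,
$$|\nabla^ju(x)|\le C_j\big(R^{s_1-j}+h^{s_1-j}\big).\tag{14}$$
Let $\ell$ be the affine Taylor polynomial of $Q_{k,x}$ at $x$. On $B(x,2h)$, the function $e^{k(\phi_k-\ell)}$ lies between two positive constants. It is the squared norm of a holomorphic map to a Hilbert space. By Cauchy's estimates, all derivatives of
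$$\zeta\mapsto(\phi_k-Q_{k,x})(x+h\zeta)$$
are bounded on the unit ball. This function is $O(h^s)$, so by interpolation each of its derivatives is $O(h^{s_1})$.

Finally, $Q_{k,x}-Q$ has bounded degree and is $O(R^s)$ on $B(x,R)$. Its $j$-th derivatives at $x$ are therefore $O(R^{s-j})$. This proves (14).

**Step 2: $(F_k)$ is of class $\mathcal C^{s_1-1}$.** By (6), the cumulants of $\alpha$ of order $j\ge1$ under $\mathbb E_x$ are $k^{1-j}\partial_\xi^j(\sigma_\xi^*\phi_k)(x)|_{\xi=0}$. These depend affinely on the derivatives of $\phi_k$ of orders $1,\dots,j$, with smooth coefficients. By (14), replacing $\phi_k$ by $Q$ changes them by at most
$$Ch^{2j-2}\sum_{i=1}^j\big(R^{s_1-i}+h^{s_1-i}\big)\le CR^{s_1-1}.$$
So all cumulants, and hence all moments, are of class $\mathcal C^{s_1-1}$.

Apply Lemma 6 with $r=h$, and expand $1/g_k$ at $\alpha_*$ to a fixed order exceeding $s$. The remainder has expectation $O(R^s)$. Hence $\mathbb E_x[1/g_k(\alpha)]$ is of class $\mathcal C^{s_1-1}$. By (5), so is $F_k$.

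**Step 3: linearization.** Let $x\in B(x_0,\rho)$. For a suitable $\ell$, the weight in Lemma 7 is $\Psi_0+w$, where
$$\Psi_0(\zeta)=A_x(\zeta)+\sum_{j\ge1}h^jQ^{(j+2)}_x(\zeta),\qquad w(\zeta)=\frac{u(x+h\zeta)-u(x)-h\nabla u(x)\cdot\zeta}{h^2}.$$
Here $Q_x^{(j)}$ is the degree $j$ Taylor term of $Q$ at $x$. On $\Omega$ we have, using (14),
$$|\Psi_0-A_x|\le Ch|\zeta|^3,\qquad|w|\le C|\zeta|^2(R+h|\zeta|)^{s_1-2}.\tag{15}$$
Take $\rho$ so small that both bounds, and also $|A_x-A|$, are at most $A_x/20$.

We construct an approximate reproducing kernel for $\Psi_0$ (compare [BBS]). Fix an integer $J\ge s$. Expand
$$e^{-\Psi_0}=e^{-A_x}\sum_jh^jb_j,$$
where $b_0=1$ and the $b_j$ are polynomials in $\zeta,\bar\zeta$. Let $\Pi$ be the orthogonal projection of $L^2(\mathbb C^n,e^{-A_x})$ onto holomorphic functions. It maps polynomials to polynomials. Define
$$a_0=\det A_x,\qquad a_j=-\sum_{i=1}^j\Pi(b_ia_{j-i}),\qquad a=\sum_{j<J}h^ja_j .$$
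The coefficients of $a$ are smooth functions of $x$, with uniform bounds on all derivatives. We claim that, for $f\in\mathcal O(\Omega)$ of finite norm,
$$\langle f,a\rangle_{\Psi_0}=f(0)+O(h^J)\,\|f\|_{3A_x/2}.\tag{16}$$

Indeed, on $\Omega$,
$$ae^{-\Psi_0}=e^{-A_x}\Big(a_0+\sum_{1\le j<J}h^jd_j+O\big(h^J(1+|\zeta|)^Ce^{A_x/10}\big)\Big),$$
where the $d_j$ are polynomials with $\Pi d_j=0$. The remainder is handled by Cauchy–Schwarz. By circular symmetry, the other terms pair only with a Taylor polynomial of $f$ of bounded degree, whose coefficients are $O(\|f\|_{3A_x/2})$. For this polynomial we may extend the integral to $\mathbb C^n$, with error $O(h^\infty)\|f\|_{3A_x/2}$. There $a_0$ contributes $f(0)$ and the $d_j$ contribute zero. This proves (16).

Taking $f=a$ gives $\|a\|_{\Psi_0}^2=|a(0)|+O(h^J)$. The probability density proportional to $|a|^2e^{-\Psi_0}$ differs on $\Omega$ from that of $\gamma_A$ by $O(R)e^{-A/2}$. By (15), $|w|\le CR^{s_1-2}(1+|\zeta|)^{s_1}$. Using $|e^{\mp w}-1\pm w|\le w^2e^{|w|}$, we get
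$$\|a\|^2_{\Psi_0\pm w}=|a(0)|\exp\Big(\mp\int_\Omega w\,d\gamma_A+O\big(R^{s_1-1}+R^{2s_1-4}\big)\Big).$$

By (16) and Cauchy–Schwarz, $|f(0)|\le\|f\|_{\Psi_0+w}\big(\|a\|_{\Psi_0-w}+O(h^J)\big)$. So Lemma 7(a) gives
$$e^{F_k(x)}\le\|a\|_{\Psi_0-w}^2+O(h^J).$$
Lemma 7(b), applied to $f=a/a(0)$, gives
$$e^{-F_k(x)}\le|a(0)|^{-2}\|a\|^2_{\Psi_0+w}+O(h^\infty).$$
Combining these bounds with (13),
$$F_k(x)=\log|a(0)|+\int_\Omega w\,d\gamma_A+O(R^{s_2-2}).\tag{17}$$

**Step 4: a linear estimate.** Let $\tilde u=\chi u$, where $\chi$ is a cutoff equal to $1$ on $B(x_0,2\rho)$ and supported in $B(x_0,3\rho)$. Put
$$f=h^{-2}(\Gamma_{h^2}\tilde u-\tilde u).$$
By (14), $\tilde u$ is bounded in $C^2$, so $f$ is uniformly bounded on $\mathbb C^n$. On $B(x_0,\rho)$ we have $f(x)=\int_\Omega w\,d\gamma_A+O(h^\infty)$. By Step 2 and (17), $f=p+O(R^{s_2-2})$ there, with $p$ in a bounded family of polynomials.

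Let $\Sigma$ be the symbol of $-\Delta_A$. Let $\kappa$ be the Schwartz function with Fourier transform $\Sigma/(e^\Sigma-1)$, and put $\kappa_h=h^{-2n}\kappa(\cdot/h)$. Taking Fourier transforms shows that $\Delta_A\Gamma_{h^2}\tilde u=\kappa_h*f$. Hence
$$\Delta_A\Gamma_{h^2}\tilde u=\kappa_h*p+O(R^{s_2-2})\quad\text{on }B(x_0,\rho/2).$$
Choose $p_1$ in a bounded family of polynomials with $\Delta_Ap_1=\kappa_h*p$. Then $v=\Gamma_{h^2}\tilde u-p_1$ is bounded on this ball and satisfies $|\Delta_Av|\le CR^{s_2-2}$.

We now run the proof of the pointwise Schauder estimate [Wa], stopping at scale $h$. Let $r_j=2^{-j}\rho$ for $1\le j\le j_0$, where $h\le r_{j_0}<2h$. Let $v_j$ be the $\Delta_A$-harmonic function on $B(x_0,r_j)$ with boundary values $v$. The maximum principle gives $|v-v_j|\le Cr_j^{s_2}$. Hence
$$|\nabla^i(v_{j+1}-v_j)|\le C_ir_j^{s_2-i}\quad\text{on }B(x_0,r_j/4).$$

Let $p_2$ be the Taylor polynomial of $v_{j_0}$ at $x_0$ of degree $m=\lfloor s_2\rfloor$. Its coefficients are bounded, since $m<s_2$. For $x\in B(x_0,\rho/4)$, choose the largest $l\le j_0$ with $|x-x_0|<r_l/2$, so that $r_l$ is comparable to $R$. Since $m<s_2<m+1$,
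$$|v-p_2|(x)\le Cr_l^{s_2}+CR^{m+1}\sum_{j\le l}r_j^{s_2-m-1}+C\sum_{j\ge l}\sum_{i\le m}r_j^{s_2-i}R^i\le CR^{s_2}.$$
Therefore, near $x_0$,
$$u=\Gamma_{h^2}\tilde u-h^2f=p_1+p_2-h^2p+O(R^{s_2}).$$
As $s_2>s+\frac14$, the proposition follows. ∎

**Proof of part 3.** By Propositions 8 and 9, $(\phi_k)$ is of class $\mathcal C^s$ for every $s$. Taking $x=x_0$ and $s_1>j$ in (14) shows that $\nabla^j\phi_k$ is locally uniformly bounded for every $j$. Since $\phi_k\to\phi$ uniformly, the convergence holds in $C^\infty_{\rm loc}(X^\circ)$. This completes the proof of the Theorem. ∎
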